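\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\lu}{\langle}
\newcommand{\ru}{\rangle}
\newcommand{\CS}{\mathcal S}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Pure absolute continuity at high energies]{Pure Absolute Continuity and the Bethe--Sommerfeld Property for Multi-dimensional Quasi-periodic Schr\"odinger Operators}
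\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-\Delta+V$ act in $L^2(\R^d)$, $d\ge2$, where $V$ is a quasi-periodic potential from any Gevrey class. We prove that, for frequencies outside a set of less than full Hausdorff dimension, the spectrum of $H$ contains a semi-axis and is purely absolutely continuous there, for every phase. At small coupling, the whole spectrum is purely absolutely continuous for most frequencies.
\end{abstract}
\maketitle

\section{Introduction}

Let $l\ge d\ge2$. Given basic frequencies $\om_1,\dots,\om_l\in[-1/2,1/2]^d$, we write $\om=(\om_1,\dots,\om_l)\in\Omega:=[-1/2,1/2]^{dl}$ and $n\om:=\sum_jn_j\om_j$ for $n\in\Z^l$. This paper concerns the operators
\begin{equation}\label{H}
H_\theta:=-\Delta+\sum_{n\in\Z^l}V_ne^{i\lu n,\theta\ru}e^{i\lu n\om,x\ru},\qquad\theta\in\T^l=(\R/2\pi\Z)^l,
\end{equation}
in $L^2(\R^d)$. We assume that, for some $C,\al_0>0$,
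\begin{equation}\label{gevrey}
V_{-n}=\overline{V_n},\qquad|V_n|\le C\exp(-|n|^{\al_0}),\qquad|n|:=\max_j|n_j|.
\end{equation}
This covers trigonometric polynomials, analytic potentials and all Gevrey classes. We prove the following two theorems.

\begin{thm}\label{main}
For any $\{V_n\}$ satisfying \eqref{gevrey} there is a set $\Omega_*\subset\Omega$, whose complement has Hausdorff dimension less than $dl$, with the following property. For each $\om\in\Omega_*$ there is $\la_*=\la_*(\om,\{V_n\})$ such that for every $\theta\in\T^l$:
\begin{itemize}
\item[(a)] the spectrum of $H_\theta$ contains $[\la_*,\infty)$;
\item[(b)] the spectrum of $H_\theta$ in $[\la_*,\infty)$ is purely absolutely continuous.
\end{itemize}
\end{thm}

\begin{thm}\label{small}
Let $\{V_n\}$ satisfy \eqref{gevrey} and let $\delta>0$. For each sufficiently small real $\ep$ there is a set of $\om\in\Omega$ of measure at least $1-\delta$ on which the operator \eqref{H} with coefficients $\{\ep V_n\}$ has purely absolutely continuous spectrum for every $\theta$.
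\end{thm}

For $d=1$, analytic potentials and Diophantine frequencies, pure absolute continuity at high energy or small coupling is due to Eliasson \cite{E}. For periodic potentials, absolute continuity was proved by Thomas \cite{Th}, and the Bethe--Sommerfeld property (a) in all dimensions by Parnovski \cite{P}. Property (a) can fail for almost periodic potentials \cite{DFG}.

The closest earlier result is that of Karpeshina, Parnovski and Shterenberg \cite{KPS}, which followed the two-dimensional work \cite{KS}. They proved that if only finitely many $V_n$ are non-zero, then for almost every $\om$ the absolutely continuous spectrum contains a semi-axis. They left open whether singular spectrum can be embedded in this semi-axis, and whether exponentially decaying coefficients can be allowed. Theorem \ref{main} answers both questions. At small coupling, Shi \cite{S1} excluded eigenvalues in a bounded range of energies for analytic potentials with frequencies parallel to the coordinate axes, and conjectured pure absolute continuity there. Theorem \ref{small} is the counterpart of this conjecture for frequencies in general position.

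As in \cite{KPS}, we work with the fibre operators $H(k)$, $k\in\R^d$, acting in $\ell^2(\Z^l)$. To obtain (b) we have to control their eigenfunctions for almost all $k$, including the eigenfunctions that are far from a single exponential. The argument has three parts.

First, we prove that at each high energy the set of momenta that are bad at scale $N$ has measure at most $e^{-N^\sigma}$, and we deduce localisation in the fibres. This part follows the scheme of Bourgain \cite{B}, which builds on \cite{BG,BGS} and was developed in \cite{JLS,S1,S2}. To start it at high energy, we use two ideas of \cite{KPS}: the Strong Diophantine Condition, and the fact that nearby resonances span a lattice of rank less than $d$. We use local parametrices in place of Green's functions, which makes the geometry of resonant clusters unnecessary.

Secondly, we pass from localisation to absolute continuity. Singular spectrum could only come from eigenfunctions with zero group velocity. We show that their energies are essentially confined to polynomially many very short intervals, so the estimate of the first part shows that they carry no weight. For related results on the density of states when the phase is one-dimensional, see \cite{GS,WXYZ}.

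Thirdly, we prove (a). A gap could open if a piece of the isoenergetic surface were carried into the bad set by a translation $n\om$. Because of curvature, the dangerous translations at a given energy lie near a finite set. As the energy varies, they sweep out a thin neighbourhood of a curve. Since $d\ge2$, most frequencies avoid it.

Section \ref{s:not} introduces the bad sets. Sections \ref{s:dio}--\ref{s:ind} estimate their measure. Sections \ref{s:loc} and \ref{s:ac} deal with localisation and absolute continuity, and Section \ref{s:iso} with isoenergetic surfaces. The theorems are deduced in Section \ref{s:fin}. Standard tools are stated in Section \ref{s:app}.

Our results fall short of the full analogue of Eliasson's theorem in one respect. As in \cite{KPS}, the set $\Omega_*$ depends on the potential and is not given by an arithmetic condition. We do not know whether the Strong Diophantine Condition alone is sufficient.

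\section{Notation and general conventions}\label{s:not}

Fix $0<\al<\min(\al_0,1)$ and $W\ge1$ such that $\sum_n|V_n|e^{4|n|^\al}\le W$. Unless stated otherwise, the positive constants $C,c$ depend only on $d,l,\al,W$. We put $Q_N:=\{n\in\Z^l:|n|\le N\}$. The Euclidean and $\ell^2$ norms are denoted by $\|\cdot\|$, and $\delta_n$ is the standard basis of $\ell^2(\Z^l)$. A \emph{dyadic} number is a power of two. A subset of $\Omega$ is \emph{negligible} if its Hausdorff dimension is less than $dl$. Cubes are closed and parallel to the axes, and a set is \emph{$\eta$-thin} if it contains no cube of side $\eta$. The complexity of a semi-algebraic set is defined in Section \ref{s:app}; facts (S1) and (S2) from there are used without comment.

The fibre operators are
\[
(H(k)u)(n):=(k+n\om)^2u(n)+\sum_mV_{n-m}u(m),
\]
where $k^2:=\sum k_i^2$, also for complex $k$. The shift by $n$ transforms $H(k+n\om)$ into $H(k)$. We write $H_N(k)$ for the restriction of $H(k)$ to $Q_N$. For a real energy $E$ we put
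\begin{gather*}
\rho:=\max(|E|,1)^{1/2},\qquad\CS:=\{k\in\R^d:|k^2-E|\le4W\},\\
\fs_N(k):=\min\{\|(H(k)-E)u\|:u\in\ell^2(Q_N),\ \|u\|=1\}.
\end{gather*}
The last quantity is non-increasing in $N$, and $\dist(E,\spec H_N(k))\le\fs_N(k)$ for real $k$.

\begin{defn}
Let $N\ge1$. An \emph{$N$-parametrix} at $(k,E)$ is a vector $g\in\ell^2(Q_N)$ with $\|g\|_1\le e^N$ such that $\psi:=\delta_0-(H(k)-E)g$ satisfies
\begin{equation}\label{par}
\sum_m|\psi(m)|e^{|m|^\al/N}\le1/2.
\end{equation}
Given $(k,E)$, a site $n$ is \emph{$N$-regular} if there is an $N$-parametrix at $(k+n\om,E)$. Shifting it by $n$, we obtain vectors $g_n,\psi_n$ with $(H(k)-E)g_n=\delta_n-\psi_n$.
\end{defn}

An $N$-regular site is $N'$-regular for all $N'\ge N$. To describe regularity by few polynomial inequalities, we put, for integer $M$ and real $k$,
\begin{equation}\label{F}
F_M(k):=\min_{g\in\ell^2(Q_M)}\bigl(\|\delta_0-(H(k)-E)g\|^2+t_M^2\|g\|^2\bigr),\qquad t_M:=e^{-M^{\al/2}}.
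\end{equation}
Let $M_*$ be a large constant. The \emph{bad set} at scale $N$ is
\[
X_N=X_N(\om,E):=\{k\in\CS:F_M(k)>M^{-2l}\text{ for all integers }M_*\le M\le N\}.
\]
It shrinks as $N$ grows. Let $P_M(k)$ be the Gram matrix of the vectors $(H(k)-E)\delta_n$, $n\in Q_M$. Its entries are polynomials of degree at most four in $(\om,E,k)$, and its least eigenvalue is $\fs_M(k)^2$. We have $F_M=1-\lu(P_M+t_M^2)^{-1}b,b\ru$ with $b=1_{Q_M}(H(k)-E)\delta_0$. By Cramer's rule, $\{(\om,E,k):k\in X_N\}$ is semi-algebraic of complexity at most $CN^l$.

\begin{lem}\label{l:par}
If $k\notin X_N$, there is an $N$-parametrix at $(k,E)$. If also $N\ge C\log(2\rho)$, it can be chosen to be an $N$-parametrix at all complex $(k',E')$ with $\|k'-k\|,|E'-E|\le e^{-2N}$.
\end{lem}
\begin{proof}
We obtain \eqref{par} with $1/4$ in place of $1/2$. If $k\notin\CS$, take $g=\delta_0/(k^2-E)$. Otherwise $F_M(k)\le M^{-2l}$ for some $M_*\le M\le N$, and we take the minimiser $g$. Then $\|g\|_1\le e^{M^{\al/2}}$. The terms of \eqref{par} with $|m|\le2M$ contribute at most $CM^{-l/2}$. If $|m|>2M$ and $n\in Q_M$, then $|m|^\al\le4|m-n|^\al-2M^\al$, so the other terms contribute at most $We^{-2M^\al}\|g\|_1$. The total is less than $1/4$ if $M_*$ is large. In both cases, passing to $(k',E')$ adds at most $C(\rho+N)e^{-N}\le1/4$.
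\end{proof}

In the rest of this section $k$ and $E$ are real, $u$ is a bounded sequence and $f:=(H(k)-E)u$. If $n$ is $N$-regular, then $u(n)=\lu f,g_n\ru+\lu u,\psi_n\ru$. In particular,
\begin{equation}\label{max}
|u(n)|\le e^N\|f\|_\infty+\tfrac12\|u\|_\infty.
\end{equation}

\begin{lem}\label{l:decay}
If all sites of a finite set $\Lambda$ are $N$-regular, then for every $n$
\[
|u(n)|\le2e^N\sup_{\Lambda+Q_N}|f|+\phi(n)\|u\|_\infty,\qquad\phi(n):=\exp\bigl(-\dist(n,\Z^l\setminus\Lambda)^\al/N\bigr).
\]
\end{lem}
\begin{proof}
Put $x:=\sup_n(|u(n)|-\phi(n)\|u\|_\infty)_+$. Only sites $n\in\Lambda$ contribute. Since $\phi(m)\le\phi(n)e^{|m-n|^\al/N}$, for such sites $|\lu u,\psi_n\ru|\le\frac12(x+\phi(n)\|u\|_\infty)$. Hence $x\le e^N\sup_{\Lambda+Q_N}|f|+x/2$.
\end{proof}

\begin{lem}\label{l:cut}
Let $M$ be a large integer. Suppose that all sites with $M/4<|n|\le M$ are $M^{\al/4}$-regular. Then:
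\begin{itemize}
\item[(i)] $\|(H(k)-E)1_{Q_{M/2}}u\|\le e^{M^{\al/3}}\sup_{Q_M}|f|+e^{-M^{2\al/3}}\|u\|_\infty$;
\item[(ii)] if $\fs_M(k)\ge e^{-M^{\al/3}}$, then $k\notin X_M$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The left side is at most $\|1_{Q_{M/2}}f\|+\sum|V_{n-m}||u(m)|$, where exactly one of $n,m$ lies in $Q_{M/2}$. The pairs with $|n-m|\ge M/8$ contribute at most $CM^le^{-(M/8)^\al}\|u\|_\infty$. For the other pairs $3M/8\le|m|\le5M/8$, and we estimate $u(m)$ by Lemma \ref{l:decay} with $\Lambda=Q_{3M/4}\setminus Q_{M/4}$ and $N=M^{\al/4}$.

(ii) Let $g$ be the minimiser in \eqref{F} and $u:=\delta_0-(H(k)-E)g$. Minimality gives $1_{Q_M}f=t_M^2g$, whence $F_M(k)=u(0)$. Since $F_M\le1$, we have $\|u\|\le1$ and $\sup_{Q_M}|f|\le t_M$. By (i),
\[
F_M(k)\le\|1_{Q_{M/2}}u\|\le e^{M^{\al/3}}\bigl(e^{M^{\al/3}}t_M+e^{-M^{2\al/3}}\bigr)\le M^{-2l}.\qedhere
\]
\end{proof}

\section{Diophantine conditions}\label{s:dio}

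We use the Strong Diophantine Condition of \cite{KPS} in the following form. Put $\tau:=ld^2+d+1$.

\begin{lem}\label{l:dio}
For $\om$ outside a negligible set, all $R\ge R(\om)$, all $r\le d$ and all linearly independent $m_1,\dots,m_r\in Q_R$, we have
\begin{equation}\label{sdc}
\Bigl\|\sum_ia_im_i\om\Bigr\|\ge R^{-\tau}\|a\|,\qquad a\in\R^r.
\end{equation}
\end{lem}
\begin{proof}
Adding standard basis vectors, we may assume $r=d$. By \cite[Section 3]{KPS}, the set of $\om\in\Omega$ with $|\det(m_1\om,\dots,m_d\om)|<x$ has measure at most $2dx^{1/d}$. Take $x=R^{-ld^2-1}$ with $R$ dyadic. The union of these sets over all $m_i\in Q_R$ has measure at most $CR^{-1/d}$ and complexity at most $R^C$, so Lemma \ref{l:thin}(iii) applies. Finally, the least singular value of the matrix $(m_1\om,\dots,m_d\om)$ is at least $cR^{1-d}$ times the modulus of its determinant.
\end{proof}

From now on, $\om$ satisfies the conclusion of this lemma.

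\section{Step zero}

In this section $E=\rho^2$ is large, and we treat the scales below $\rho$. Put $\kappa:=2\tau+5$ and $\sigma_0:=\al\kappa^{-d-1}/3$.

\begin{lem}\label{l:zero}
Let $N\le\rho$ be sufficiently large in terms of $R(\om)$. Then $\fs_N(k)\le e^{-N^{\sigma_0}}$ for all $k\in X_N$. If $N\le\rho^{1/2}$, then
\begin{equation}\label{zero}
\meas X_N\le C\rho^{d-1}N^le^{-N^{\sigma_0}}.
\end{equation}
\end{lem}
\begin{proof}
Let $k\in X_N$ and $\mathcal R:=\{n:k+n\om\in\CS\}$. For $n\in\mathcal R$ we have
\begin{equation}\label{res}
\bigl|2\lu k,n\om\ru+\|n\om\|^2\bigr|\le8W.
\end{equation}
Put $R_0:=\lfloor N^{\kappa^{-d-1}}\rfloor$ and $R_{j+1}:=R_j^\kappa$. For $0\le j\le d$, let $U_j\subset\R^l$ be the span of $\mathcal R\cap Q_{R_j}$. Suppose that $m_1,\dots,m_r\in\mathcal R\cap Q_{R_j}$ are independent and $r\le d$. By \eqref{res} and \eqref{sdc}, the projection $k'$ of $k$ onto the span of the vectors $m_i\om$ satisfies $\|k'\|\le CR_j^{\tau+2}<\rho/2$. Hence $r<d$. Thus $\dim U_j<d$ for all $j$, and $U_j=U_{j+1}$ for some $j<d$.

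Take this $j$, and let the $m_i$ form a basis of $U_j$. Each $n\in\mathcal R\cap Q_{R_{j+1}}$ is their linear combination, so $\lu k,n\om\ru=\lu k',n\om\ru$. Now \eqref{res} gives $\|n\om\|\le CR_j^{\tau+2}$, and \eqref{sdc} gives $|n|\le CR_j^{2\tau+3}<R_{j+1}/4$. The sites outside $\mathcal R$ are $1$-regular. Therefore Lemma \ref{l:cut}(ii) applies with $M=R_{j+1}$ and gives $\fs_N(k)\le\fs_M(k)<e^{-M^{\al/3}}\le e^{-N^{\sigma_0}}$.

If $N\le\rho^{1/2}$, the radial derivative of $H_N(k)$ on $\CS$ is a diagonal matrix with entries $2\rho+O(N)\ge1$. So on each ray, each eigenvalue stays within $e^{-N^{\sigma_0}}$ of $E$ on a subset of $\CS$ of length at most $2e^{-N^{\sigma_0}}$. This proves \eqref{zero}.
\end{proof}

\section{Preparation for the induction: Bourgain type lemmas}

The lemmas of this section are versions of \cite[Lemmas 1.18 and 1.20]{B}. We include proofs, since we need the integer vectors to have just one large coordinate. Here $T\ge2$, $\eta\le1$, and $C$ depends only on the numbers of variables.

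\begin{lem}\label{l:steep}
Let $\{S_\om\}_{\om\in\Omega}$ be a family of complexity at most $T$ of $\eta$-thin subsets of $[-T,T]^d$. Then, for $1\le M\le M'$,
\[
\meas\{\om\in\Omega:n\om\in S_\om\text{ for some }M<|n|\le M'\}\le T^C\bigl(M^{-1}+(M')^l\eta\bigr).
\]
\end{lem}
\begin{proof}
Put $b:=M/(dT^{C_0})$, where $C_0$ is the exponent in Lemma \ref{l:thin}(ii). We may assume $b\ge1$ and $M\eta<1$, as otherwise the bound is trivial. Let $\phi(\om,y):=\min(1,\dist(y,S_\om))$, with $S_\om=\emptyset$ for $\om\notin\Omega$. For a coordinate vector $v$ of $\R^{dl}$, let $B_v$ be the set of $\om\in\Omega$ such that, for some $y$,
\begin{equation}\label{dini}
\limsup_{h\to0}|\phi(\om+hv,y)-\phi(\om,y)|/|h|>b.
\end{equation}
Such $y$ lie in $[-T-1,T+1]^d$. Consider a line $\om(t)=\om(0)+tv$. For $\om(t)\in B_v$, choose $y(t)$ satisfying \eqref{dini} one coordinate at a time, always taking the midpoint of the leftmost component of the set of possible values. The functions $y(t)$ and $\chi(t):=\phi(\om(t),y(t))$ have complexity at most $T^C$ and are bounded by $CT$. Hence $\int(\|y'\|+|\chi'|)\,dt\le T^C$. Since $\phi$ is $1$-Lipschitz in $y$, \eqref{dini} implies $\|y'\|+|\chi'|>b$ at all but finitely many of these $t$. Thus $\meas B_v\le T^C/M$.

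Fix $n$ with $|n_j|>M$. Suppose that the set $\{\om\in\Omega\setminus\bigcup_vB_v:n\om\in S_\om\}$ contains a cube of side $\eta$ with vertex $\om^0$. On this cube, each function $\phi(\cdot,y)$ is $b$-Lipschitz in every coordinate. Varying only $\om_j$, we get $\phi(\om^0,n\om)\le\phi(\om,n\om)+db\eta=db\eta$. So the $db\eta$-neighbourhood of $S_{\om^0}$ contains a cube of side $M\eta=T^{C_0}db\eta$, contrary to Lemma \ref{l:thin}(ii). Hence our set is $\eta$-thin, and its measure is at most $T^C\eta$. It remains to sum over $n$.
\end{proof}

\begin{lem}\label{l:elim}
Let $\{A_t\}_{t\in\R^p}$ be a family of complexity at most $T$ of $\eta$-thin subsets of $[-T,T]^a$, and let $s=ap+1$. Then the set $\bigcup_t(A_t)^s\subset\R^{as}$ has measure at most $T^C\eta$.
\end{lem}
\begin{proof}
Let $\hat A_t$ be the union of the cubes of the $\eta$-grid that meet $A_t$. By Lemma \ref{l:thin}(i), $\meas\hat A_t\le T^C\eta$. Whether a given cube meets $A_t$ is decided by the signs of $T^C$ polynomials in $t$ of degree at most $T^C$. So there are at most $(T^C\eta^{-a})^p$ different sets $\hat A_t$. The union of the sets $(\hat A_t)^s$ therefore has measure at most $T^C\eta^{s-ap}$.
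\end{proof}

\begin{lem}\label{l:ann}
Let $\{A_{\om,t}\}$, $\om\in\Omega$, $t\in\R^{d+1}$, be a family of complexity at most $T$ of $\eta$-thin subsets of $[-T,T]^d$. Let $J,Z\ge2$ be integers, $s:=d(d+1)+1$ and $K:=(2lsZ)^s$. There is a set $\CB\subset\Omega$ of complexity at most $(TJ^K)^C$, with
\[
\meas\CB\le T^C\bigl(J^{-1}+J^{Kls}\eta^{1/(ds)}\bigr),
\]
such that for all $\om\notin\CB$ and all $t$ there is an integer $M\in[J,J^K]$ for which $n\om\notin A_{\om,t}$ whenever $M^{1/Z}<|n|\le M$.
\end{lem}
\begin{proof}
Put $J_1:=J$ and $J_{i+1}:=J_i^{2lsZ}$. Let $\CB$ be the set of $\om$ for which there are $t$ and $n_1,\dots,n_s$ with $J_i<|n_i|\le J_i^Z$ and $n_i\om\in A_{\om,t}$. Only the measure estimate needs a proof.

Let $S^s$ be the set of $(\om,y_1,\dots,y_s)$ such that all $y_i$ lie in $A_{\om,t}$ for some $t$. By Lemma \ref{l:elim}, its fibre over each $\om$ has measure less than $h^{ds}$, where $h:=T^C\eta^{1/(ds)}$. We may assume $h\le1$. Recursively, let $S^{i-1}$ be the set of $(\om,y_1,\dots,y_{i-1})$ over which the fibre of $S^i$ is not $h$-thin. By Fubini's theorem, $S^0=\emptyset$. So for $\om\in\CB$ there is $i$ such that $n_i\om$ lies in the fibre of $S^i$ over $(\om,n_1\om,\dots,n_{i-1}\om)$, and this fibre is $h$-thin. We apply Lemma \ref{l:steep} to these thin fibres for each choice of $n_1,\dots,n_{i-1}$. There are at most $CJ_i/J$ such choices, and at most $CJ^{Kls}$ choices of $n_1,\dots,n_i$. Summation gives the estimate.
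\end{proof}

\section{Induction}\label{s:ind}

In this section we extend \eqref{zero} to all scales, in the form
\begin{equation}\label{ldt}
\meas X_N(\om,E)\le e^{-N^\sigma}.
\end{equation}
Note that \eqref{ldt} makes $X_N$ an $\eta_N$-thin set, where $\eta_N:=\exp(-N^\sigma/(2d))$. Put $Z:=\lceil12l/\al\rceil$ and take $K$ from Lemma \ref{l:ann}. A small $\gamma=\gamma(d,l,\al)\le\al/24$ is fixed in the next proof, and then
\[
D:=2K/\gamma,\qquad\sigma:=\min\{\sigma_0/(4D),\ \al/(24K)\}.
\]

\begin{lem}\label{l:step}
For each large dyadic $J$ there is a set $\CB_J\subset\Omega$ of complexity at most $J^C$ and measure at most $2J^{-1/2}$ with the following property. Suppose that $\om\notin\CB_J$, $\rho\le J^\gamma$, and \eqref{ldt} holds at the scales $N:=J^{\gamma\sigma/2}$ and $N':=J^\gamma$. Then:
\begin{itemize}
\item[(i)] for each $\xi\in\R^d$ with $\|\xi\|\le J^{2\gamma}$ there is an integer $M\in[J,J^K]$ such that $\xi+n\om\notin X_N$ for $M^{1/Z}<|n|\le M$;
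\item[(ii)] $\meas X_{J^K}\le\exp(-J^{\al/12})$.
\end{itemize}
\end{lem}
\begin{proof}
(i) For $t=(\xi,E)$, put $A_{\om,t}:=X_N(\om,E)-\xi$ if this set is $\eta_N$-thin, $\rho\le J^\gamma$ and $\|\xi\|\le J^{2\gamma}$. Otherwise put $A_{\om,t}:=\emptyset$. Lemma \ref{l:ann} applies with $T=J^{C\gamma}$, where $C=C(d,l)$. We fix $\gamma$ so that the factor $T^C$ in that lemma is at most $J^{1/2}$, and take $\CB_J:=\CB$.

(ii) Cover $\CS$ by balls $B(\xi,r)$, $\xi\in\CS$, of radius $r:=e^{-5N}$ and total volume at most $C\rho^d$. Fix one of them, and take $M$ from (i). Let $\Lambda_0:=Q_{M^{1/Z}}$ and $\Lambda:=Q_M\setminus\Lambda_0$, so that $q:=\#\Lambda_0\le CM^{\al/12}$. By Lemma \ref{l:par}, all sites of $\Lambda$ are $N$-regular for every $k\in B(\xi,r)$.

Let $P'(k)$ be the block of $P_M(k)$ corresponding to $\Lambda$. Applying \eqref{max} to vectors supported in $\Lambda$, we get $P'(\xi)\ge e^{-3N}$. The polynomial matrix $P_M(k)$ and its first derivatives are bounded by $CM^5$ for complex $k$ with $\|k-\xi\|\le1$. Hence $\|P'(k)^{-1}\|\le2e^{3N}$ when $\|k-\xi\|\le e^{-4N}$. In this complex ball, the Schur complement $S(k)$ of $P'(k)$ is a holomorphic $q\times q$ matrix with $\|S(k)\|\le e^{4N}$.

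Since $\meas X_{N'}\le e^{-N^2}$, there is a real $k_0\in B(\xi,r)$ with $k_0+n\om\notin X_{N'}$ for all $n\in Q_M$. By \eqref{max}, $P_M(k_0)\ge e^{-3N'}$. As $S^{-1}$ is a block of $P_M^{-1}$, we obtain $|\det S(k_0)|\ge e^{-3qN'}$. Note that $qN'\le CM^{\al/8}$.

Apply Lemma \ref{l:cartan}, with $R=2r$ and $h=M^{\al/8}$, to $\det S$ on each real line through $k_0$, and integrate in polar coordinates. This gives $|\det S(k)|\ge\exp(-CM^{\al/4})$ on $B(\xi,r)$, outside a subset of relative measure $C\exp(-M^{\al/8})$. For these $k$, the bound $\|S^{-1}\|\le\|S\|^{q-1}/|\det S|$ and the block inversion formula give $\|P_M(k)^{-1}\|\le\exp(CM^{\al/4})$. Thus $\fs_M(k)\ge e^{-M^{\al/3}}$, and $k\notin X_M$ by Lemma \ref{l:cut}(ii). Since $X_{J^K}\subset X_M$, we conclude that $\meas X_{J^K}\le C\rho^d\exp(-J^{\al/8})$.
\end{proof}

By Lemma \ref{l:thin}(iii), after removing a negligible set we may assume that $\om\notin\CB_J$ for all dyadic $J\ge J(\om)$.

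\begin{thm}\label{t:ldt}
There is $\rho_0$, depending on $\om$ only through $R(\om)$ and $J(\om)$, such that \eqref{ldt} holds for all $E\ge\rho_0^2$ and $N\ge\rho^{\sigma/2}$.
\end{thm}
\begin{proof}
For $\rho^{\sigma/2}\le N\le\rho^{1/2}$, \eqref{zero} gives $\meas X_N\le\exp(-N^{\sigma_0/2})$. Since $X_N$ shrinks and $D\sigma\le\sigma_0/4$, this proves \eqref{ldt} for $N\le\rho^D$. If $N>\rho^D$, choose a dyadic $J$ with $J^K\le N<(2J)^K$. Then $J^\gamma\ge\rho$, and the two scales required in Lemma \ref{l:step} lie in $[\rho^{\sigma/2},N^{1/2}]$. By induction, $\meas X_N\le\exp(-J^{\al/12})\le e^{-N^\sigma}$.
\end{proof}

\begin{defn}
A bounded open interval $I$ is \emph{admissible} for $\om$ if there is $N_0$ such that \eqref{ldt} holds whenever $N\ge N_0$ and $\dist(E,I)\le1$.
\end{defn}

\section{Localisation in the fibres}\label{s:loc}

Here we remove double resonances, in the spirit of \cite{BG}. The quantitative form of the result will allow us to treat every phase $\theta$.

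Put $\mu_{k,n}(Y):=\lu1_Y(H(k))\delta_0,\delta_n\ru$ and $\mu_k:=\mu_{k,0}$. Projecting $\delta_n$ onto the cyclic subspace of $\delta_0$, we can write
\begin{equation}\label{rn}
d\mu_{k,n}(E)=u_{k,E}(n)\,d\mu_k(E),\qquad\int|u_{k,E}(n)|^2d\mu_k(E)\le1,\qquad u_{k,E}(0)=1.
\end{equation}
The identity $\lu1_Y(H(k))\delta_0,H(k)\delta_n\ru=\int_YE\,d\mu_{k,n}$ shows that $(H(k)-E)u_{k,E}=0$ pointwise for $\mu_k$-a.e. $E$.

\begin{thm}\label{t:loc}
For $\om$ outside a negligible set, every admissible $I$, every ball $B\subset\R^d$ and all sufficiently large $|n|$,
\[
\int_B|\mu_{k,n}|(I)\,dk\le\exp(-|n|^c).
\]
\end{thm}
\begin{proof}
Let $J$ be a large dyadic number, $N:=J^{\al/4}$ and $\eta:=\eta_N$. Let $Y_{\om,y}$ be the set of $k\in[-J,J]^d$ for which there are an integer $M\in[J,J^K]$ and $E'\in\spec H_M(k)$, $|E'|\le J^2$, such that $X_N(\om,E')$ is $\eta$-thin and contains $k+y$. This family has complexity at most $J^C$. For fixed $\om$ and $k$, the set of such $y$ has measure at most $J^C\eta$. By Fubini's theorem, the set
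\[
S_\om:=\{y:Y_{\om,y}\text{ is not }\eta^{1/(2d)}\text{-thin}\}\subset[-CJ,CJ]^d
\]
has measure at most $J^C\eta^{1/2}$, and so it is $\eta^{1/(3d)}$-thin. Put $\Lambda:=Q_{J^{A+2}}\setminus Q_{J^A}$, with a large constant $A$. By Lemmas \ref{l:steep} and \ref{l:thin}(iii), for $\om$ outside a negligible set and all large $J$ we have $n\om\notin S_\om$ for all $n\in\Lambda$. Then $Y_J:=\bigcup_{n\in\Lambda}Y_{\om,n\om}$ has measure at most $\exp(-J^c)$.

Let $J$ be large in terms of $\om,I,B$. Let $k\in B\setminus Y_J$ and $E\in I$. Consider a solution of $(H(k)-E)u=0$ such that
\begin{equation}\label{growth}
u(0)=1,\qquad|u(m)|\le e^N(1+|m|)^l\quad\text{for all }m.
\end{equation}
For $R\ge J$, the truncation $u^R:=1_{Q_{2R}}u$ satisfies $\|u^R\|_\infty\le e^N(3R)^l$, and $|(H(k)-E)u^R|\le e^{-R^\al}$ on $Q_R$. Take $M$ from Lemma \ref{l:step}(i) with $\xi=k$. Applying Lemma \ref{l:cut}(i) to $u^M$, we get $\fs_M(k)\le e^{-N^2}$. So $|E-E'|\le e^{-N^2}$ for some $E'\in\spec H_M(k)$.

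As $I$ is admissible, $X_N(\om,E')$ is $\eta$-thin. Since $k\notin Y_J$, it contains none of the points $k+n\om$, $n\in\Lambda$. By Lemma \ref{l:par}, all sites of $\Lambda$ are $N$-regular at the energy $E$. Lemma \ref{l:decay}, applied to $u^R$ with $R=2J^{A+2}$, now gives
\[
|u(n)|\le e^{-N}\qquad\text{for }J^{A+1}\le|n|\le(2J)^{A+1}.
\]
By \eqref{rn} and Chebyshev's inequality, $u_{k,E}$ satisfies \eqref{growth} outside a set of $\mu_k$-measure $Ce^{-2N}$. By the Cauchy--Schwarz inequality, $|\mu_{k,n}|(I)\le Ce^{-N}$ for the above $k$ and $n$. On $Y_J$ we use the bound $|\mu_{k,n}|(I)\le1$.
\end{proof}

We call $u$ \emph{rapidly decaying} if $|u(n)|\le C_0\exp(-|n|^{c_0})$ for some $C_0,c_0>0$.

\begin{cor}\label{c:loc}
For $\om$ and $I$ as above and a.e. $k$, the measure $\mu_k|_I$ is carried by eigenvalues of $H(k)$ that have rapidly decaying eigenvectors.
\end{cor}
\begin{proof}
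For a.e. $k$ we have $\int_I\sum_n\exp(|n|^{c/2})|u_{k,E}(n)|\,d\mu_k(E)<\infty$.
\end{proof}

\section{Absolute continuity}\label{s:ac}

We first show that the eigenvalues of almost all fibres avoid a given null set. Then we return to $L^2(\R^d)$.

\begin{lem}\label{l:null}
Let $I$ be admissible and let $\mathcal N\subset I$ be a Borel set of measure zero. For a.e. $k$, the operator $H(k)$ has no rapidly decaying eigenvector with eigenvalue in $\mathcal N$.
\end{lem}
\begin{proof}
Fix a closed ball $B$ and $C_0,c_0>0$. In this proof, constants may depend on them and on $I$. It is enough to consider the compact set $\mathcal T\subset B\times\bar I\times\ell^2$ of triples $(k,E,u)$ with $H(k)u=Eu$, $\|u\|=1$ and $|u(n)|\le C_0\exp(-|n|^{c_0})$. The \emph{velocity} $v:=2\sum_n(k+n\om)|u(n)|^2$ is continuous on $\mathcal T$. Any two triples satisfy
\[
(E'-E)\lu u',u\ru=\sum_n\lu k'-k,k+k'+2n\om\ru\,u'(n)\overline{u(n)}.
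\]
If $\|u'-u\|\le1/2$, it follows that
\begin{equation}\label{hf}
|E'-E-\lu v,k'-k\ru|\le C\|k'-k\|\bigl(\|k'-k\|+\|u'-u\|\bigr).
\end{equation}

\emph{Part I: non-zero velocity.} A triple with velocity $v_0\ne0$ has a compact neighbourhood in $\mathcal T$ on which $|E'-E-\lu v_0,k'-k\ru|\le\frac12\|v_0\|\|k'-k\|$. On this neighbourhood $E$ is a Lipschitz function of $k$, and it is bi-Lipschitz on each line parallel to $v_0$. By Fubini's theorem, the preimage of $\mathcal N$ has measure zero. Countably many such neighbourhoods cover all triples with $v\ne0$.

\emph{Part II: zero velocity.} Let $\mathcal T_0\subset\mathcal T$ be the set where $v=0$. We show that its projection to $B$ has measure zero. Let $L$ be large and $r:=e^{-3L}$. Truncating $u$ to $|n|\le L^{2/c_0}$ and taking a net, we cover $\mathcal T_0$ by at most $\exp(L^{C_1})$ compact subsets, called pieces, on each of which $k$ and $u$ vary by at most $r$. By \eqref{hf}, within a piece
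\begin{equation}\label{flat}
|E'-E|\le C_2r\|k'-k\|.
\end{equation}
Put $N:=L^{2(C_1+2)/c_0}$ and $\ep:=\exp(-N^{c_0/2})=\exp(-L^{C_1+2})$. Let $\la_j(k)$ be the ordered eigenvalues of $H_N(k)$. They are locally Lipschitz functions of complexity at most $N^C$. Truncating $u$ to $Q_N$, we see that each triple satisfies $|E-\la_j(k)|\le\ep$ for some $j$. We then say that it has index $j$.

Let $G_j$ be the set of $k\in B$ where all partial derivatives of $\la_j$ exist and have modulus at most $2C_2r$. Almost every other point of $B$ lies in one of the sets $\{\pm\partial_i\la_j>2C_2r\}$. Such a set meets each line in the $i$th direction in at most $N^C$ intervals. If two triples of index $j$ from one piece lie over one of these intervals, then \eqref{flat} gives $\|k'-k\|\le2\ep/(C_2r)$. Summing over intervals, pieces and indices, we see that the triples that have an index $j$ with $k\notin G_j$ project to a set of measure at most $N^C\exp(L^{C_1})\ep/r$. This tends to zero as $L\to\infty$.

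Next, take a grid of mesh $N^{-C_3}$ with $C_3$ large. By (S3), the cubes that meet some $G_j$ without being contained in it have total volume $o(1)$. On a cube contained in $G_j$, the function $\la_j$ varies by at most $Cr$. Hence there are at most $N^C$ numbers $E_i\in\bar I$ such that, apart from a set of $k$ of measure $o(1)$, each triple in $\mathcal T_0$ satisfies $|E-E_i|\le e^{-2L}$ for some $i$.

For such a triple, let $n$ be a site where $|u|$ is maximal. Then $n\in Q_L$ if $L$ is large. By \eqref{max}, this site is not $L$-regular at the energy $E$. By Lemma \ref{l:par}, $k+n\om\in X_L(\om,E_i)$. By \eqref{ldt}, these $k$ form a set of measure at most $N^CL^le^{-L^\sigma}$, which also tends to zero.
\end{proof}

\begin{thm}\label{t:ac}
Let $\om$ be as in Theorem \ref{t:loc} and let $I$ be admissible. Then, for every $\theta$, the operator $H_\theta$ has no singular spectrum in $I$.
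\end{thm}
\begin{proof}
Let the unitary Fourier transform $\hat f$ of $f$ belong to $C_0^\infty(\R^d)$. Let $d\theta$ be the normalised Haar measure. For continuous $\varphi$ vanishing at infinity,
\begin{equation}\label{dual}
\int_{\T^l}e^{-i\lu n,\theta\ru}\lu\varphi(H_\theta)f,f\ru\,d\theta=\int\varphi\,d\nu_n,\qquad\nu_n:=\int_{\R^d}\hat f(k)\overline{\hat f(k+n\om)}\,\mu_{k,n}\,dk.
\end{equation}
Indeed, for $\varphi(E)=(E-z)^{-1}$ with $|\operatorname{Im}z|>W$, the Neumann series of the two sides in powers of the potential coincide term by term. These functions span a dense subspace in the uniform norm.

By Theorem \ref{t:loc}, $\sum_n|\nu_n|(I)<\infty$. The function $\theta\mapsto\lu\varphi(H_\theta)f,f\ru$ is continuous. If $\varphi$ is supported in $I$, then by \eqref{dual} its Fourier series converges absolutely, and so represents it at every point. Thus, for every $\theta$, the spectral measure of $f$ equals $\sum_ne^{i\lu n,\theta\ru}\nu_n$ on $I$.

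Let $\mathcal N\subset I$ be a Borel null set. By Corollary \ref{c:loc} and Lemma \ref{l:null}, $\mu_k(\mathcal N)=0$ for a.e. $k$. By \eqref{rn}, $\nu_n(\mathcal N)=0$ for all $n$. So the spectral measure of $f$ is absolutely continuous on $I$, and such $f$ are dense.
\end{proof}

\section{Isoenergetic surfaces}\label{s:iso}

In this section $E=\rho^2$ is large, and we construct approximate eigenfunctions with this energy. As in \cite{KPS}, we follow a nested sequence of patches on the isoenergetic surface. We write points of $\R^d$ as $(z,k_d)$ with $z\in\R^{d-1}$, and fix an integer $a\ge4/\sigma$.

\subsection{Translates of curved patches}
An \emph{$L$-cap} is the graph of a $C^3$ function $h$ on a ball of radius $\exp(-L^{\sigma/2})$ in $\R^{d-1}$ such that
\begin{equation}\label{cap}
\|\nabla h\|\le1,\qquad L^{-1}\le-\nabla^2h\le1,\qquad\|\nabla^3h\|\le1.
\end{equation}

\begin{lem}\label{l:cap}
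There is an integer $A\ge4/\al$ such that the following holds for $\om$ outside a negligible set and all large dyadic $L$. Suppose that $1\le E\le L^2$, that \eqref{ldt} holds at scale $L$, and that $\Sigma\subset X_L$ is an $L$-cap. Then $\Sigma+n\om\not\subset X_L$ whenever $L^A<|n|\le L^{aA}$.
\end{lem}
\begin{proof}
Put $\eta:=\eta_L$ and $r:=\eta^{1/3}$. We consider only pairs $(\om,E)$ with $1\le E\le L^2$ for which $X_L$ is $\eta$-thin. Let $X^+$ be the closed $\eta$-neighbourhood of $X_L$. For $p\in\R^{d-1}$, $\|p\|\le1$, let $\tilde\Pi(p)$ be the set of pairs $(k,q)$, where $q$ is a symmetric matrix with $L^{-1}\le q\le1$, such that
\[
k+\bigl(z,\lu p,z\ru-\tfrac12\lu qz,z\ru\bigr)\in X^+\qquad\text{for all }\|z\|\le r.
\]
Let $\Pi(p)$ be the projection of $\tilde\Pi(p)$ to the variable $k$.

We claim that $\Pi(p)$ is covered by $L^C$ balls of radius $r$. The set $\tilde\Pi(p)$ has at most $L^C$ components. So, if the claim fails, it contains a path $(k(t),q_t)$, $0\le t\le1$, with $\|k(t)-k(0)\|\le r/4$ and equality at $t=1$. Write $k(t)=(z_t,b_t)$. The functions
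\[
h_t(z):=b_t+\lu p,z-z_t\ru-\tfrac12\lu q_t(z-z_t),z-z_t\ru,\qquad\|z-z_0\|\le r/2,
\]
are $2$-Lipschitz, and their graphs lie in $X^+$. We have
\[
(h_1-h_0)(z_1)-(h_1-h_0)(z_0)\ge\|z_1-z_0\|^2/L.
\]
If $\|z_1-z_0\|<r/20$, then $|b_1-b_0|\ge r/5$ and $|(h_1-h_0)(z_0)|\ge r/10$. In either case, $|h_1-h_0|\ge cr^2/L$ at $z_0$ or at $z_1$. By continuity in $t$, the region between the graphs of $h_0$ and $h_1$ lies in $X^+$. Hence $X^+$ contains a cube of side $cr^2/L$. But $X^+$ is $L^Cr^3$-thin by Lemma \ref{l:thin}(ii). This proves the claim.

Let $Y_{\om,E}$ be the set of $y$ for which $\{p:y\in\Pi(p)-\Pi(p)\}$ contains a cube of side $r^{1/(2d)}$. Such a cube contains one of the at most $Cr^{-1/2}$ points of $r^{1/(2d)}\Z^{d-1}$ in the unit ball. So $Y_{\om,E}$ is covered by $L^Cr^{-1/2}$ balls of radius $2r$. The union $A_E\subset\R$ of its projections to the first two coordinate axes is therefore $r^{1/3}$-thin. By Lemma \ref{l:elim}, the set $\bigcup_EA_E\times A_E$ has area at most $L^Cr^{1/3}$. Hence $S_\om:=\bigcup_EY_{\om,E}\subset[-CL,CL]^d$ is $r^{1/(4d)}$-thin. This is where $d\ge2$ is essential. The family $S_\om$ has complexity at most $L^C$. By Lemmas \ref{l:steep} and \ref{l:thin}(iii), we can fix $A$ so that, for $\om$ outside a negligible set and large $L$, we have $n\om\notin S_\om$ for $L^A<|n|\le L^{aA}$.

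Finally, suppose that $\Sigma$ and $\Sigma+n\om$ lie in $X_L$. Let $z$ belong to the ball concentric with the domain of $h$ and of half its radius, and let $p=\nabla h(z)$. By Taylor's formula, both $(z,h(z))$ and $(z,h(z))+n\om$ lie in $\Pi(p)$. By \eqref{cap}, these $p$ fill a ball of radius $\exp(-L^{\sigma/2})/(4L)$, which is much larger than $r^{1/(2d)}$. So $n\om\in S_\om$, a contradiction.
\end{proof}

\subsection{Step one}
Lemma \ref{l:cap} only applies when $|n|$ exceeds a power of $\rho$. Shorter translations are treated here by monotonicity and curvature, two ideas taken from \cite[Sections 5 and 10]{KPS}. Our scales are
\[
M_0:=\lfloor\rho^{1/(20(l+\tau))}\rfloor,\quad L_0:=M_0^{\al/4},\qquad L_{j+1}:=L_j^a,\quad M_j:=L_j^A\quad(j\ge1),
\]
where $L_1$ is the least dyadic number not below $\rho^a$. Thus $L_j\le M_j^{\al/4}$ and $L_j^2\le L_{j+1}^{\sigma/2}$ for all $j\ge0$.

By \eqref{sdc}, the unit vectors $v$ with $|\lu v,m\om\ru|<\rho^{-1/10}$ for some $0<|m|\le M_0$ form a set of measure at most $CM_0^{l+\tau}\rho^{-1/10}=o(1)$. Choose $v$ outside this set and within $1/10$ of $(0,\dots,0,1)$. For complex $k$ within $2\rho^{3/4}$ of $\pm\rho v$,
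\begin{equation}\label{nonres}
|(k+m\om)^2-k^2|\ge\rho^{9/10},\qquad0<|m|\le M_0.
\end{equation}
In these two balls, $H_{M_0}(k)-k^2$ has one simple eigenvalue $f(k)$ with $|f|\le W$, while all its other eigenvalues have modulus at least $\rho^{9/10}/2$. The function $f$ is holomorphic. By Cauchy's estimates,
\begin{equation}\label{cauchy}
\|\nabla^if\|\le C\rho^{-3i/4},\qquad i\le3,
\end{equation}
within $\rho^{3/4}$ of $\pm\rho v$. Put $\la(k):=k^2+f(k)$. Near $\rho v$, the equation $\la(k)=E$ defines the graph $\Sigma_0$ of a function $h_0$ on a unit ball, and
\begin{equation}\label{h0}
\|\nabla h_0\|\le1/2,\qquad1/(2\rho)\le-\nabla^2h_0\le2/\rho,\qquad\nabla^3h_0=o(1).
\end{equation}
It is described by $\det(H_{M_0}(k)-E)=0$ and $|k^2-E|\le W$, so its complexity is at most $\rho^C$.

\begin{lem}\label{l:one}
If $\rho$ is large, there is $k_0\in\Sigma_0$ such that $k_0+n\om\notin X_{L_0}$ for $0<|n|\le M_1$.
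\end{lem}
\begin{proof}
Suppose not, and put $\ep:=\exp(-L_0^{\sigma_0})$. By Lemma \ref{l:zero}, for each $k\in\Sigma_0$ there are $y=n\om$, $0<|n|\le M_1$, and an index $i$ such that
\begin{equation}\label{stuck}
k+y\in\CS,\qquad|\la_i(k+y)-E|\le\ep,
\end{equation}
where $\la_i$ are the ordered eigenvalues of $H_{M_0}$. There are at most $\rho^C$ pairs $(y,i)$. By Lemma \ref{l:thin}(i), one pair serves on the part of $\Sigma_0$ over a ball of radius $r=\rho^{-C}$. Let $k$ be the point over the centre, let $\nu$ be the unit normal there, and let $y'$ be the tangential component of $y$. By \eqref{sdc} and \eqref{stuck}, $\rho^{-C}\le\|y\|\le3\rho$.

Consider unit speed geodesics $\zeta(t)$, $|t|\le r$, on $\Sigma_0$ with $\zeta(0)=k$. By \eqref{cauchy}, we have $\lu\zeta,\zeta'\ru=o(1)$, and $\zeta''$ is a normal vector of length $(1+o(1))/\rho$.

Suppose that $\|y'\|\ge\rho^{1/2}$, and take $\zeta'(0)=y'/\|y'\|$. The derivative of $H_{M_0}(\zeta(t)+y)$ is diagonal, with entries $2\lu\zeta+y+m\om,\zeta'\ru\ge2\rho^{1/2}-CM_0\ge1$. So $\la_i$ increases by at least $2r$ along this curve, contrary to \eqref{stuck}.

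Suppose that $\|y'\|<\rho^{1/2}$. Since $k+y\in\CS$, we have $k+y=\pm k+O(\rho^{1/2})$. By \eqref{nonres}, the eigenvalue in \eqref{stuck} is $\la(\cdot+y)$. Hence the function
\[
G(\xi):=\la(\xi+y)-\la(\xi)=2\lu\xi,y\ru+y^2+f(\xi+y)-f(\xi)
\]
satisfies $|G\circ\zeta|\le\ep$. As $|(G\circ\zeta)'''|\le\rho^C$, the first two derivatives of $G\circ\zeta$ at zero are $O(\rho^C\ep^{1/3})$, for each geodesic. On the other hand, \eqref{cauchy} gives
\[
\nabla G(k)=2y+O(\rho^{-3/2}\|y\|),\qquad\nabla^2G(k)=O(\rho^{-9/4}\|y\|).
\]
Here we use the mean value theorem for the plus sign, and $\|y\|\ge\rho$ for the minus sign. Since the tangential part of $\nabla G(k)$ is $O(\rho^C\ep^{1/3})$, we get $|\lu\nabla G(k),\nu\ru|\ge\|y\|$. Then $|(G\circ\zeta)''(0)|\ge\|y\|/(2\rho)\ge\rho^{-C}$, a contradiction.
\end{proof}

\subsection{Further steps}

\begin{thm}\label{t:iso}
Let $\om$ satisfy the conclusions of Theorem \ref{t:ldt} and Lemma \ref{l:cap}, and let $E$ be sufficiently large. Then there are $k_j\in\R^d$ and finitely supported vectors $u_j$ such that $\|u_j-\delta_0\|_1\le C\rho^{-9/10}$ and $\|(H(k_j)-E)u_j\|_1\to0$.
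\end{thm}
\begin{proof}
Start from the point $k_0$ of Lemma \ref{l:one}. For $0<|n|\le M_0$, put $g_n:=\delta_n/((k_0+n\om)^2-E)$. By \eqref{nonres}, these are shifted $1$-parametrices for complex $k$ with $\|k-k_0\|\le1/\rho$, and the sum in \eqref{par} is $O(\rho^{-9/10})$ there.

Suppose that real points $k_0,\dots,k_j$ have been chosen so that
\begin{equation}\label{hyp}
k_i+n\om\notin X_{L_i}\quad\text{for }M_i<|n|\le M_{i+1},\ i\le j,
\end{equation}
and $\|k_{i+1}-k_i\|\le2e^{-3L_i}$ for $i<j$. Let $\CD_i$ be the complex ball with centre $k_i$ and radius $e^{-2L_i}$, and let $\CD_i'$ be the concentric ball of half that radius. Then $\CD_{i+1}\subset\CD_i'$. For $M_i<|n|\le M_{i+1}$, Lemma \ref{l:par} provides a shifted $L_i$-parametrix $g_n$ valid on $\CD_i$. Once chosen, the vectors $g_n$ are never changed.

\emph{Reduction to a scalar equation.} Let $k\in\CD_j$. Put $\psi_n(k):=\delta_n-(H(k)-E)g_n$ and $\Psi x:=\sum_nx(n)\psi_n(k)$. Let $\|x\|_*:=\sum_n|x(n)|\exp(|n|^{\al/2})$. For $n\ne0$ we have
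\[
|m|^{\al/2}-|n|^{\al/2}\le|m-n|^\al|n|^{-\al/2}.
\]
Together with \eqref{par}, this shows that $\Psi$ has norm at most $1/2$ with respect to both $\|\cdot\|_*$ and $\|\cdot\|_1$. Let $\pi_i$ be the restriction to $Q_{M_i}\setminus\{0\}$, and regard $V=(V_n)$ as a vector. For $i\le j+1$, define
\[
x_i:=-(1-\pi_i\Psi)^{-1}\pi_iV,\qquad u_i(k):=\delta_0+\sum_nx_i(n)g_n.
\]
Then $\|x_i\|_*\le2W$. Hence $\|u_i-\delta_0\|_1\le C\rho^{-9/10}$ and, since $g_n(0)=0$, we have $\|u_i\|_\infty=u_i(0)=1$. A direct calculation gives
\begin{equation}\label{red}
(H(k)-E)u_i=\Phi_i(k)\delta_0+w_i,\qquad\Phi_i:=k^2-E+V_0-(\Psi x_i)(0),
\end{equation}
where $w_i$ is the restriction of $V-\Psi x_i$ to $\Z^l\setminus Q_{M_i}$. The function $\Phi_i$ is rational, of degree at most $CM_i^l$. For $i\le j$ we have $(1-\pi_{i+1}\Psi)(x_{i+1}-x_i)=-\pi_{i+1}w_i$ on $\CD_i$. Therefore
\begin{equation}\label{diff}
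\|w_i\|_1\le2We^{-L_i^2}\quad(i\le j+1),\qquad\sup_{\CD_i}|\Phi_{i+1}-\Phi_i|\le2We^{-L_i^2}\quad(i\le j).
\end{equation}

The function $\Phi_0$ is the Schur complement of $H_{M_0}(k)-E$ at the site $0$. It is real for real $k$ and vanishes on $\Sigma_0$. By Cauchy's estimates in the ball of radius $1/\rho$, we have $\partial_d\Phi_0(k_0)\ge\rho$, and the derivatives of $\Phi_0$ up to order four are $O(\rho^4)$ on $\CD_0$. We add the condition $\operatorname{Re}\Phi_j(k_j)=0$, which holds for $j=0$, to the inductive assumption.

\emph{The next patch.} By \eqref{diff} and Cauchy's estimates, $\|\Phi_{j+1}-\Phi_0\|_{C^3(\CD_j')}\le e^{-L_0}$. So the derivatives of $\Phi_{j+1}$ up to order three on $\CD_j'$ differ from those of $\Phi_0$ at $k_0$ by at most $2e^{-L_0}$. Also, $|\operatorname{Re}\Phi_{j+1}(k_j)|\le2We^{-L_j^2}$. By the implicit function theorem and \eqref{h0}, the equation $\operatorname{Re}\Phi_{j+1}=0$ defines a graph $\Sigma$ over a ball of radius $e^{-3L_j}$, lying within $2e^{-3L_j}$ of $k_j$. It satisfies \eqref{cap} with $L:=L_{j+1}$, and its complexity is at most $L^C$.

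Let $k\in\Sigma$. Pairing \eqref{red} with $u_{j+1}$ and taking imaginary parts, we get $|\Phi_{j+1}(k)|\le\|w_{j+1}\|_1$. Thus
\begin{equation}\label{approx}
\|(H(k)-E)u_{j+1}(k)\|_1\le4We^{-L^2}.
\end{equation}
By \eqref{max}, the site $0$ is not $L$-regular. Hence $\Sigma\subset X_L$.

Suppose that each $k\in\Sigma$ satisfies $k+n\om\in X_L$ for some $L^A<|n|\le L^{aA}$. By Lemma \ref{l:thin}(i), a single $n$ then serves over a cube of side $L^{-C}e^{-3dL_j}\ge2\exp(-L^{\sigma/2})$. This contradicts Lemma \ref{l:cap}. So we can choose $k_{j+1}\in\Sigma$ satisfying \eqref{hyp}, which completes the induction. By \eqref{approx}, the vectors $u_j(k_j)$ have the required properties.
\end{proof}

\section{Proofs of the main results}\label{s:fin}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega_*$ be the complement of the four negligible sets removed in Sections \ref{s:dio}, \ref{s:ind}, \ref{s:loc} and \ref{s:iso}, and let $\om\in\Omega_*$. By Theorem \ref{t:ldt}, each bounded open interval in $(\rho_0^2+1,\infty)$ is admissible. So (b) follows from Theorem \ref{t:ac}.

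For large $E$, take $k_j,u_j$ from Theorem \ref{t:iso} and put $U_j(x):=\sum_nu_j(n)e^{i\lu n,\theta\ru}e^{i\lu k_j+n\om,x\ru}$. Then $1/2\le|U_j|\le3/2$, each $\nabla U_j$ is bounded, and $\|(H_\theta-E)U_j\|_\infty\to0$. Multiplying $U_j$ by $\chi(x/R)$, where $0\ne\chi\in C_0^\infty(\R^d)$, and letting $R\to\infty$, we get $\dist(E,\spec H_\theta)\le2\|(H_\theta-E)U_j\|_\infty$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
For $|\ep|\le1$ we can use the same $\al$ and $W$, so the estimates of Sections \ref{s:dio}--\ref{s:ind} are uniform in $\ep$. Outside a set of $\om$ of measure $\delta$, the numbers $R(\om)$ and $J(\om)$ are bounded in terms of $\delta$. For these $\om$, Theorem \ref{t:ldt} holds with a large $\rho_0$ independent of $\ep$. For $E\le-\rho_0^2$ the set $\CS$ is empty.

Let $|E|\le\rho_0^2$, $\rho_0^{\sigma/2}\le N\le\rho_0^D$ and $M:=\lfloor N\rfloor$. Suppose that $\ep$ is small in terms of $\rho_0$. Taking $g=\delta_0/(k^2-E)$ in \eqref{F}, we see that $|k^2-E|\le e^{-M^{\al/3}}$ on $X_N$. This gives \eqref{ldt} for these $N$. The induction in the proof of Theorem \ref{t:ldt}, with $\rho_0$ in place of $\rho$, extends it to all larger $N$. Thus every bounded open interval is admissible, and Theorem \ref{t:ac} applies after removing a further null set of $\om$.
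\end{proof}

\section{Appendices}\label{s:app}

\subsection{Appendix 1. Semi-algebraic sets}
A subset of $\R^a$ has \emph{complexity at most $T$}, $T\ge2$, if it is a Boolean combination of sign conditions on at most $T$ real polynomials of degree at most $T$. The coefficients are unrestricted. The complexity of a function is that of its graph, and the complexity of a family $\{A_t\}$ is that of $\{(t,x):x\in A_t\}$. Below, $C$ depends only on the number of variables.

\begin{itemize}
\item[(S1)] A set defined by a first order formula with a fixed number of free and quantified real variables, involving at most $T$ polynomials of degree at most $T$, has complexity at most $T^C$ \cite[Chapter 14]{BPR}.
\item[(S2)] A set of complexity at most $T$ has at most $T^C$ connected components, and they are path connected. Any $q$ polynomials of degree at most $T$ in $p$ variables realise at most $(CqT)^p$ vectors of signs \cite[Chapters 5 and 7]{BPR}.
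\item[(S3)] Let $Y\subset\R^a$ have complexity at most $T$, and divide a cube into $q^a$ equal cubes. At most $T^Cq^{a-1}$ of them meet both $Y$ and its complement. Indeed, such cubes meet the zero set of the product of the non-zero defining polynomials, and the bound of \cite{Wo} for the volume of its neighbourhood applies.
\end{itemize}
By (S1) and (S2), the domain of a function of one variable of complexity at most $T$ splits into at most $T^C$ points and intervals on which the function is differentiable and monotone. The ordered eigenvalues of $H_N(k)$ have complexity at most $N^C$: by Descartes' rule, the number of eigenvalues above $x$ is determined by the signs of the characteristic polynomial and its derivatives at $x$.

\begin{lem}\label{l:thin}
Let $Y\subset[-T,T]^a$ be $\eta$-thin, $\eta\le1$, and of complexity at most $T$.
\begin{itemize}
\item[(i)] The cubes of the $\eta$-grid that meet $Y$ have total volume at most $T^C\eta$.
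\item[(ii)] The closed $\eta$-neighbourhood of $Y$ is $T^C\eta$-thin.
\item[(iii)] Suppose that for large dyadic $J$ the sets $Y_J\subset\Omega$ have complexity at most $J^b$ and measure at most $J^{-c}$, with fixed $b,c>0$. Then the set of points lying in infinitely many $Y_J$ is negligible.
\end{itemize}
\end{lem}
\begin{proof}
Every cube of side $\eta$ meets the complement of $Y$, so (i) follows from (S3). If the neighbourhood in (ii) contains a cube of side $q\eta$, $q\in\mathbb N$, then $Y$ meets at least $cq^a$ of the $\eta$-cubes forming the concentric cube of side $(q+4)\eta$. By (S3), $q\le T^C$. In (iii), by (S3) there is an integer $b'$ such that the cubes of the $J^{-b'}$-grid that meet $Y_J$ have total volume at most $2J^{-c}$. The sum of their sides raised to the power $dl-c/(2b')$ is at most $2J^{-c/2}$, which is summable over dyadic $J$.
\end{proof}

\subsection{Appendix 2. Cartan's lemma}
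The following statement is contained in \cite[Lecture 11]{L}.

\begin{lem}\label{l:cartan}
Let $\phi$ be holomorphic in $\{|t|\le6R\}$, with $|\phi|\le e^U$ and $|\phi(0)|\ge e^{-U}$. For each $h\ge1$ we have $\log|\phi(t)|\ge-CUh$ in $\{|t|\le R\}$, outside a union of discs whose radii sum to at most $Re^{-h}$. The constant $C$ is absolute.
\end{lem}

\end{document}
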